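\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\e{\varepsilon}
\def\l{\lambda}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\d{\delta}
\def\k{\kappa}
\def\p{\partial}
\def\iu{\mathrm{i}}
\def\Op{\mathcal{H}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\begin{document}

\title{On infinitely many spectral gaps in H\"older continuous photonic crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Maxwell operator in a three-dimensional periodic non-magnetic medium. The Bethe--Sommerfeld conjecture for this operator states that its spectrum has only finitely many gaps. We disprove it for continuous media: for each $\a<\frac12$ there is a periodic real diagonal permittivity of class $C^\a$, arbitrarily close to the unit matrix, for which the number of gaps is infinite. Our media belong to a class in which the Maxwell equations separate. In this class the number of gaps is generically infinite for $\a<\frac12$ and always finite for $\a>\frac12$. As a consequence, a smooth isotropic dielectric of arbitrarily small contrast can have a complete band gap. In each dimension $d\geqslant2$ we also construct a periodic scalar elliptic operator with $C^\a$ coefficients whose spectrum has finite Lebesgue measure. The proofs turn neighbouring periodicity cells into distant perturbations of each other.
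\end{abstract}

\section{Introduction}

The spectrum of a periodic elliptic operator consists of bands, which may be separated by gaps. In one dimension there are usually infinitely many gaps. In higher dimensions the bands tend to overlap at high energies, and the Bethe--Sommerfeld conjecture says that only finitely many gaps remain. For Schr\"odinger operators with smooth periodic potentials it was proved in dimension two in \cite{DT}, in dimension three in \cite{Sk}, in dimension four in \cite{HM} and in all dimensions in \cite{Pa}. More general perturbations of lower order were treated in \cite{PS}. All these works start from an operator with constant principal coefficients.

Much less is known when the principal coefficients are periodic. The main example is the Maxwell operator of a photonic crystal, see the surveys \cite{K1}, \cite{K2}. Here a gap is a range of frequencies at which light cannot propagate, whatever its direction and polarization. The existence of gaps was established for media of high contrast \cite{FK}, \cite{Fi}. Vorobets \cite{Vo} proved that the number of gaps is finite for sufficiently smooth planar crystals with a permittivity of the form $\e_1(x_1)+\e_2(x_2)$. In the opposite direction, Ammari, Gao and Qiu \cite{AGQ} have recently constructed periodic operators $-\dv A\nabla$ in the plane with infinitely many gaps, and showed that such bounded matrices $A$ are generic in the $L_1$ metric. They leave the three-dimensional Maxwell operator to future work and point out that the conjecture remains open for continuous coefficients.

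Continuity is a real constraint, since on the scale of a short wave a continuous medium has small contrast. One therefore meets a second question: can an arbitrarily small contrast produce a complete gap in three dimensions? Numerical optimization of isotropic crystals has found gaps for ratios of refractive indices above roughly $1.9$ \cite{Me}. Physical arguments in favour of lower contrasts were given in \cite{Ma}. We know of no proof.

In this paper we answer both questions. We show that the conjecture fails for the three-dimensional Maxwell operator with a H\"older continuous permittivity, and that there is no threshold for the contrast. We also pass from bounded to H\"older continuous coefficients, and from the plane to all dimensions, in the existence result of \cite{AGQ}.

Our construction shares one feature with the work of Borisov and Golovina \cite{BG} on distant perturbations. They consider finitely many perturbations joined by long periodic stretches whose Floquet exponents at a given energy are non-real. The perturbations then interact exponentially weakly, and near this energy the glued operator is described, up to exponentially small errors, by finitely many eigenvalues of the separate pieces. We create such stretches inside one periodicity cell, and do so for all short waves at once. We use an oscillation whose local period shrinks to zero. For each large wave number it contains a nearly periodic stretch that is much longer than the corresponding decay length. The cells then behave as distant perturbations, the spectrum stays exponentially close to the eigenvalues of one cell, and there are too few of these to fill an interval.

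Several ingredients are borrowed. Oscillations with a varying period are the chirped mirrors of optics \cite{Sz}, and H\"older coefficients trapping short waves appear in \cite{CZ}. Thin one-dimensional spectra were obtained by joining different periodic blocks in \cite{Av}, and sums of such spectra were used for limit-periodic potentials in \cite{DFG}. Two further steps are needed for the Maxwell system. The first is a separation of variables for a class of anisotropic non-magnetic media, for which we know no earlier reference. The second deals with waves running along the mirrors, which the mirrors do not confine. We move these waves away from the chosen frequency by combining Wegner's argument \cite{We} with the Lov\'asz local lemma.

\section{Problem and results}

\subsection{Problem}

Let $\e=\e(x)$ be a continuous, real symmetric, positive definite $3\times3$ matrix, periodic with respect to $\Z^3$. The magnetic permeability equals one. We study the operator
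\begin{equation*}
\Op_\e:=\e^{-1}\curl\curl
\end{equation*}
in $L_2(\R^3;\mathbb{C}^3)$ with the scalar product $(\e E,E')$. It is the self-adjoint operator defined by the form $\|\curl E\|^2$, and its positive spectrum is the same as that of $\curl\e^{-1}\curl$. A \emph{gap} is a connected component of $(0,+\infty)\setminus\spec\Op_\e$. The spectrum is unbounded, so there are infinitely many gaps exactly when the resolvent set contains arbitrarily large positive numbers.

A function is \emph{quasi-periodic} with quasi-momentum $k\in\R^3$ if $E(x+m)=e^{\iu k\cdot m}E(x)$ for $m\in\Z^3$. We use the same term in one dimension. Norms of such functions are taken over one cell. We call $k$ \emph{generic} if $k_j\notin2\pi\Z$ for all $j$. By $\Op_\e(k)$ we denote the above operator on quasi-periodic fields. We need three standard facts, see \cite{K1}, \cite{K2}.
\begin{itemize}
\item[(F1)] A number $\l>0$ lies in $\spec\Op_\e$ if and only if it is an eigenvalue of some $\Op_\e(k)$. The eigenvalues with generic $k$ are dense in the positive spectrum.
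\item[(F2)] The positive spectrum of $\Op_\e(k)$ is discrete. For $\l\geqslant1$ there are at most $C\l^{3/2}$ eigenvalues in $(0,\l]$, where $C$ depends only on the upper and lower bounds for $\e$.
\item[(F3)] If $\l\notin\spec\Op_\e$, the same holds for all permittivities uniformly close to $\e$.
\end{itemize}

Let $(\b_1,\b_2,\b_3):=(-1,0,1)$. Given a triple $U=(U_1,U_2,U_3)$ of continuous real $1$-periodic functions of one variable with
\begin{equation}\label{small}
\max|U_l|<\tfrac1{20},\qquad l=1,2,3,
\end{equation}
we define
\begin{equation}\label{eps}
\e(U):=\diag(\e_1,\e_2,\e_3),\qquad \e_j(x):=1+\sum_{l=1}^3(\b_j-\b_l)U_l(x_l).
\end{equation}
Thus $\e_1=1-U_2-2U_3$, $\e_2=1+U_1-U_3$ and $\e_3=1+2U_1+U_2$. Note that $\e_j$ does not depend on $x_j$.

Let $\mathfrak{B}^\a$ be the set of triples that obey (\ref{small}) and lie in the closure of the smooth triples in the $C^\a$ norm. It is an open subset of a Banach space. The closure contains all triples of class $C^{\a'}$ with $\a'>\a$.

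\subsection{Main results}

\begin{theorem}\label{th1}
Let $0<\a<\frac12$. For all $U$ in a dense $G_\d$ subset of $\mathfrak{B}^\a$ the operator $\Op_{\e(U)}$ has infinitely many gaps. In particular, there are periodic permittivities with infinitely many gaps that are arbitrarily close to the unit matrix in $C^\a$.
\end{theorem}

\begin{theorem}\label{th2}
If $U$ obeys (\ref{small}) and belongs to $C^\a$ with $\a>\frac12$, then $\Op_{\e(U)}$ has finitely many gaps.
\end{theorem}

\begin{theorem}\label{th3}
For each $\d>0$ there is a smooth periodic scalar function $\e$ with $|\e-1|<\d$ such that $\Op_\e$ has a gap.
\end{theorem}

\begin{theorem}\label{th4}
Let $d\geqslant2$ and $0<\a<\frac12$. There are a $\Z^d$-periodic function $\varrho$ and a $\Z^d$-periodic real symmetric matrix $A$, arbitrarily close in $C^\a$ to $1$ and to the unit matrix, with the following property. The spectra of $-\varrho^{-1}\Delta$ in $L_2(\R^d,\varrho\,dx)$ and of $-\dv A\nabla$ in $L_2(\R^d)$ have finite Lebesgue measure. In particular, both operators have infinitely many gaps.
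\end{theorem}

We comment on the scope of these results. Theorem~\ref{th2} shows that the exponent $\frac12$ is sharp within class (\ref{eps}); it says nothing about other media. The conjecture for general smooth coefficients remains open. The permittivity in Theorem~\ref{th1} is anisotropic. For isotropic media we obtain one gap at arbitrarily small contrast, and we do not know whether a continuous scalar permittivity can have infinitely many. The gaps we construct are narrow and lie at wavelengths much smaller than the period.

\section{Auxiliary problems}

\subsection{Separation of variables}

In this subsection $\e=\e(U)$. Let $\l>0$, $\tau\in\R\setminus\{\b_1,\b_2,\b_3\}$ and
\begin{equation*}
c_l:=(\b_l-\tau)^{-1},\qquad \k_l:=\l(\tau-\b_l),\qquad \mathcal{A}_l:=c_l\p_l^2-\l U_l(x_l).
\end{equation*}
For $u\in H^2_{loc}(\R^3)$ consider the field $E$ with components $E_j=c_j\p_ju$. We have
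\begin{equation*}
(\curl\curl E)_j=\p_j\sum_l(c_l-c_j)\p_l^2u,\qquad c_l-c_j=(\b_j-\b_l)c_jc_l.
\end{equation*}
Since $\e_j$ commutes with $\p_j$, this gives
\begin{equation}\label{id}
(\curl\curl E-\l\e E)_j=c_j\p_j\Big(\sum_l(\b_j-\b_l)\mathcal{A}_lu-\l u\Big).
\end{equation}
Suppose that real numbers $s_1,s_2,s_3$ satisfy
\begin{equation}\label{s}
\sum_l(\b_j-\b_l)s_l=1\ \text{ for all } j,\qquad\text{that is,}\qquad s_1+s_2+s_3=0,\quad s_1-s_3=1.
\end{equation}
For $u=g_1(x_1)g_2(x_2)g_3(x_3)$, identity (\ref{id}) becomes
\begin{equation}\label{res}
(\curl\curl E-\l\e E)_j=c_jg_j'\sum_{l\ne j}(\b_j-\b_l)\,c_l\big(g_l''+\k_l(U_l+s_l)g_l\big)\,g_m,
\end{equation}
where $m$ is the index different from $j$ and $l$. Hence $E$ solves the Maxwell equations if
\begin{equation}\label{ode}
-g_l''=\k_l(U_l+s_l)g_l,\qquad l=1,2,3.
\end{equation}
The next lemma shows that these solutions detect the whole spectrum.

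\begin{lemma}\label{lm1}
Let $k$ be generic and let $\l>0$ be an eigenvalue of $\Op_\e(k)$. Then there are $\tau\in(-1,1)\setminus\{0\}$ and $s_l$ obeying (\ref{s}) such that each equation (\ref{ode}) has a non-trivial quasi-periodic solution. Moreover, $|s_l|\leqslant\frac{11}{10}$.
\end{lemma}

\begin{proof}
All functions on $\R^3$ in this proof have quasi-momentum $k$. Since $k$ is generic, each $\p_j$ is injective and $\Delta:H^2\to L_2$ is invertible. By (\ref{small}),
\begin{equation*}
\Big\|\sum_j(\e_j-1)\p_j^2\phi\Big\|\leqslant\tfrac{3\sqrt3}{20}\|\Delta\phi\|.
\end{equation*}
So the operator $\dv\e\nabla=\sum_j\e_j\p_j^2$ is also invertible from $H^2$ to $L_2$.

Let $X$ be the space of fields $E\in L_2$ with $\curl E\in L_2$ and $\dv\e E=0$. We claim that $X\subset H^1$. Write $E=E^0+\nabla\phi$ with $\dv E^0=0$. Then $E^0\in H^1$ and $\dv\e\nabla\phi=-\sum_j\e_j\p_jE^0_j\in L_2$. This equation has only one solution in $H^1$, so $\phi\in H^2$.

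Let $\b:=\diag(\b_1,\b_2,\b_3)$, $S:=\sum_lU_l$ and $T:=\sum_l\b_lU_l$, so that $\e=1-T+S\b$. For $E\in X$ we have
\begin{equation*}
0=\sum_j\e_j\p_jE_j=(1-T)\dv E+S\dv\b E.
\end{equation*}
Thus $\dv E=f\dv\b E$ with a real function $f$ that does not depend on $E$. For fields in $H^1$ we have $(\curl Y,\curl Y')=(\nabla Y,\nabla Y')-(\dv Y,\dv Y')$. Therefore
\begin{equation}\label{sym}
(\curl\b E,\curl E')=(\curl E,\curl\b E'),\qquad E,E'\in X.
\end{equation}

For $E\in X$ put $\mathcal{K}E:=\b E-\nabla u$, where $u\in H^2$ solves $\dv\e\nabla u=\dv\e\b E$. Then $\mathcal{K}E\in X$ and $(\e\mathcal{K}E,E')=(\e\b E,E')$ for $E'\in X$. So $\mathcal{K}$ is symmetric and its norm is at most one. The eigenspace of $\l$ lies in $X$. If $E$ belongs to it, then by (\ref{sym})
\begin{equation*}
(\curl\mathcal{K}E,\curl E')=(\curl E,\curl\b E')=\l(\e E,\b E')=\l(\e\mathcal{K}E,E'),\qquad E'\in X.
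\end{equation*}
If $E'$ is a gradient, the first and the last expressions vanish. Hence $\mathcal{K}$ maps this finite-dimensional eigenspace into itself, and it has an eigenvector $E$ there:
\begin{equation*}
(\b-\tau)E=\nabla u,\qquad \tau\in[-1,1].
\end{equation*}
If $\tau=\b_l$, then $\p_lu=0$ and $u=0$. So only the component $E_l$ can be non-zero, and $\dv\e E=0$ gives $\p_lE_l=0$, that is, $E=0$. Thus $\tau\ne\b_l$ for all $l$, and $E_j=c_j\p_ju$ with $u\ne0$.

By (\ref{id}) and the injectivity of $\p_j$ we get $\sum_l(\b_j-\b_l)\mathcal{A}_lu=\l u$ for each $j$. Each $\mathcal{A}_l$ is a self-adjoint operator in one variable with a discrete spectrum. Expand $u$ in products $g_1g_2g_3$ of their eigenfunctions, $\mathcal{A}_lg_l=\l s_lg_l$. Any product entering with a non-zero coefficient satisfies (\ref{s}) and (\ref{ode}).

Finally, (\ref{ode}) gives $\k_l\int(U_l+s_l)|g_l|^2\geqslant0$. Since $\k_1>0>\k_3$, we obtain $s_1\geqslant-\frac1{20}$ and $s_3\leqslant\frac1{20}$. Together with (\ref{s}) this yields the stated bound.
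\end{proof}

\subsection{A mirror for all short waves}

Given $0<\a<\frac12$, we fix a natural number $a$ with $\a<\frac{a}{2a+2}$. We let $\g:=\frac1{16a+16}$ and
\begin{equation*}
\Phi(y):=y^a\sin(\pi y^{-2a-1})\quad\text{for } 0<y\leqslant1,\qquad \Phi(y):=0\quad\text{otherwise}.
\end{equation*}
On $(0,1)$ we have $|\Phi(y)|\leqslant y^a$ and $|\Phi'(y)|\leqslant Cy^{-a-2}$. Hence $\Phi$ is H\"older continuous with exponent $\frac a{2a+2}$.

\begin{lemma}\label{lm2}
There are $\d_0>0$ and $\k_0>0$, depending only on $a$, with the following property. Let $\k\in\R$, $|\k|\geqslant\k_0$, and let a real function $B\in C[0,1]$ satisfy
\begin{equation}\label{B}
|B|\leqslant|\k|^\g,\qquad \max B-\min B\leqslant\d_0,\qquad |B(y)-B(y')|\leqslant\d_0y^a\ \text{ if }\ |y-y'|\leqslant y^{a+1}.
\end{equation}
Then there is an interval $J\subset(0,1)$ of length at least $|\k|^{-1}$ such that each solution of
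\begin{equation}\label{mir}
-g''=\k(\Phi+B)g
\end{equation}
obeys $\|g\|_{H^1(J)}\leqslant e^{-|\k|^\g}\|g\|_{L_2(0,1)}$.
\end{lemma}

\begin{proof}
We may assume that $g$ is real. We shall find an interval $I=[y_*-\ell,y_*+\ell]\subset(0,1)$, a function $p$ with $1\leqslant p\leqslant|\k|$ and a number $\nu$, all independent of $g$, and also a function $F$, such that on $I$
\begin{equation}\label{vir}
|F|\leqslant W,\qquad F'\geqslant\nu W,\qquad\text{where } W:=(g')^2+p^2g^2,
\end{equation}
and $\ell\geqslant|\k|^{-1}$, $\nu\ell\geqslant c|\k|^{2\g}$ with a fixed $c>0$.

This suffices. Indeed, by (\ref{vir}) the function $n(t):=\int_{y_*-t}^{y_*+t}W\,dy$ satisfies $\nu n\leqslant n'$, so $n(\ell/2)\leqslant e^{-\nu\ell/2}n(\ell)$. The equation gives $\|g\|_{H^1(0,1)}\leqslant C\k^2\|g\|_{L_2(0,1)}$. We can thus take the middle half of $I$ as $J$.

Fix $\d_1>0$ and closed intervals $I_\pm\subset(0,1)$ on which $\pm\Phi\geqslant4\d_1$. We take $\d_0\leqslant\d_1$ and put $b:=B(0)\sgn\k$.

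Suppose first that $b\leqslant2\d_1$. Then $\k(\Phi+B)\leqslant-\d_1|\k|$ on one of the intervals $I_\pm$. On that interval (\ref{vir}) holds with $p^2=\d_1|\k|$, $F=2pgg'$ and $\nu=2p$.

Now let $b>2\d_1$, so that $\frac12|\k|b\leqslant\k B\leqslant\frac32|\k|b$. Put
\begin{equation*}
\phi:=-\tfrac\pi2y^{-2a-1},\qquad p:=\phi'=\tfrac\pi2(2a+1)y^{-2a-2}.
\end{equation*}
Then $\Phi=-y^a\sin2\phi$. By continuity there is $y_*\in(0,\frac12)$ with $p(y_*)^2=\k B(y_*)$. We write $\asymp$ for two-sided bounds with constants depending only on $a$, and $o(1)$ refers to $|\k|\to\infty$. We let
\begin{equation*}
p_*:=p(y_*),\qquad M:=|\k|y_*^a,\qquad \ell:=\d_0y_*^{a+1}/b.
\end{equation*}
We have $p_*^2\asymp y_*^{-4a-4}\asymp|\k|b$. Hence $y_*\leqslant C|\k|^{-4\g}$, and on $I$
\begin{equation}\label{o1}
\frac{p}{p_*}=1+o(1),\qquad \frac{M}{p_*^2}\asymp\frac{y_*^a}{b}=o(1),\qquad \frac{|p'|}{M}\asymp by_*^{a+1}=o(1).
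\end{equation}
On $I$ we also have
\begin{equation*}
|p^2-p_*^2|\leqslant Cp_*^2\ell/y_*\leqslant C\d_0M,\qquad |\k B-p_*^2|\leqslant\d_0M,\qquad |\k|y^a=M(1+o(1)),
\end{equation*}
where the second bound follows from (\ref{B}). So on $I$ equation (\ref{mir}) reads
\begin{equation*}
-g''=(p^2+w)g,\qquad w=-(\sgn\k)M\sin2\phi+O(\d_0M).
\end{equation*}
The function $z:=(g'+\iu pg)e^{-\iu\phi}$ satisfies $|z|^2=W$ and
\begin{equation}\label{z}
z'=\frac{\iu w+p'}{2p}\big(z-\bar ze^{-2\iu\phi}\big).
\end{equation}
By (\ref{o1}) it follows that
\begin{equation*}
(\sgn\k)(\RE z^2)'=\frac M{p_*}\Big(\frac{1-\cos4\phi}2|z|^2+\sin2\phi\,\IM z^2+\big(O(\d_0)+o(1)\big)|z|^2\Big).
\end{equation*}
We remove the oscillating terms by letting
\begin{equation*}
2F:=(\sgn\k)\RE z^2+\frac M{p_*^2}\Big(\frac{\sin4\phi}8|z|^2+\frac{\cos2\phi}2\IM z^2\Big).
\end{equation*}
Since $|z'|\leqslant CM|z|/p_*$, we get $2F'=\frac M{p_*}\big(\frac12+O(\d_0)+o(1)\big)|z|^2$. For small $\d_0$ and large $\k_0$ this proves (\ref{vir}) with $\nu=M/(8p_*)$. It remains to note that
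\begin{equation*}
\nu\ell\asymp\frac{\d_0}{y_*b^2}\geqslant c|\k|^{2\g},\qquad \ell\asymp\frac{\d_0}{b(|\k|b)^{1/4}}\geqslant|\k|^{-1}.\qedhere
\end{equation*}
\end{proof}

For $0<r<1$ we put $\Phi_r(x):=r^{1/2}\Phi(x/r)$. The $C^\a$ norm of any sum of translates of $\Phi_r$ with disjoint supports is at most $Cr^{1/2-\a}$. The substitution $x=x_0+ry$ turns the equation $-g''=\k\big(\Phi_r(x-x_0)+V(x)\big)g$ into (\ref{mir}), with
\begin{equation}\label{scale}
\k r^{5/2}\ \text{ in place of }\k,\qquad B(y)=r^{-1/2}V(x_0+ry).
\end{equation}

In what follows $\l_0$ is a large parameter. By $O(\l_0^{-\infty})$ we denote a quantity that decays faster than any power of $\l_0$, uniformly in the other varying parameters. We say that an interval $I$ \emph{screens} an equation $-g''=Qg$ if it contains an interval $J$ of length at least $\l_0^{-2}$ such that
\begin{equation*}
\|g\|_{H^1(J)}\leqslant O(\l_0^{-\infty})\|g\|_{L_2(I)}\quad\text{for all solutions } g.
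\end{equation*}
Cutting a solution off inside $J$ then produces an error $O(\l_0^{-\infty})\|g\|_{L_2(I)}$ in the equation.

\begin{lemma}\label{lm3}
Let $Q$ be $1$-periodic and $|Q|\leqslant C\l_0$. Suppose that a subinterval of $(0,1)$ screens the equation $-g''=Qg$, and that this equation has a non-trivial quasi-periodic solution. Then there is a periodic function $\tilde g\in H^2_{loc}(\R)$ with
\begin{equation*}
\|\tilde g\|=1,\qquad \pi\leqslant\|\tilde g'\|\leqslant C\l_0^{1/2},\qquad \|\tilde g''+Q\tilde g\|=O(\l_0^{-\infty}).
\end{equation*}
\end{lemma}

\begin{proof}
Multiply the solution by a cut-off function that rises from $0$ to $1$ on the right half of $J$ and falls back to $0$ on the left half of $J+1$. The product is supported in an interval of length one and keeps at least half of the norm. We normalize it and extend it periodically. The lower bound for $\|\tilde g'\|$ is the Poincar\'e inequality, and the upper bound follows from the equation.
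\end{proof}

\section{Opening of a gap}

In this section we prove Theorem~\ref{th1}. For $N\in\mathbb{N}$, consider the set of $U\in\mathfrak{B}^\a$ for which $\Op_{\e(U)}$ has a resolvent point in $(N,+\infty)$. By (F3) it is open. By the Baire theorem it is enough to show that it is dense. So we fix a smooth $U^0\in\mathfrak{B}^\a$. For each large $\l_0$ we shall find a triple $U$, within a prescribed $C^\a$ distance from $U^0$, such that $(\l_0-1,\l_0+1)$ is not contained in $\spec\Op_{\e(U)}$.

\subsection{Construction of the medium}

We fix a small $r_0>0$ with $r_0^{1/2}\max|(U_l^0)'|\leqslant\d_0/2$ for all $l$. The constants below may depend on $a$, $U^0$ and $r_0$. We let
\begin{equation*}
\eta:=\frac1{2a+2},\qquad q:=\big\lfloor\l_0^{\g/(10a+30)}\big\rfloor,\qquad r:=q^{-2a-6},\qquad G:=q^{\eta/2},\qquad \xi_i:=\frac{i+\frac12}q,\quad i\in\Z.
\end{equation*}
Let $t=(t_i)_{i\in\Z}$ be a $q$-periodic sequence in $[0,1]$. By $T_t$ we denote the continuous function that is linear between the nodes $\xi_i$ and satisfies $T_t(\xi_i)=q^{\eta-1}t_i$. Then $|T_t|\leqslant q^{\eta-1}$ and $|T_t'|\leqslant q^\eta$, so
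\begin{equation}\label{T}
|T_t(x)-T_t(x')|\leqslant q^{-\eta}|x-x'|^{\frac a{a+1}}.
\end{equation}
We define
\begin{equation}\label{U}
U_l^t(x):=U^0_l(x)+\sum_{n\in\Z}\Phi_{r_0}(x-n)+\sum_{i\in\Z}\Phi_r(x-\xi_i)+T_t(x).
\end{equation}
The first sum places one main mirror in each period. The second sum places $q$ small mirrors, and $T_t$ tunes the pieces between them. As $\l_0\to\infty$, we have
\begin{equation*}
\|U_l^t-U_l^0\|_{C^\a}\leqslant Cr_0^{1/2-\a}+o(1)
\end{equation*}
uniformly in $t$. So for small $r_0$ and large $\l_0$, any triple of functions (\ref{U}) lies in $\mathfrak{B}^\a$ and is as close to $U^0$ as required.

\begin{lemma}\label{lm4}
Let $\l_0$ be large, $|s|\leqslant2$, and let $l$ and $t$ be arbitrary. The equation $-g''=\k(U_l^t+s)g$ is screened
\begin{itemize}
\item[(a)] by the interval $(0,r_0)$ if $G/5\leqslant|\k|\leqslant3\l_0$;
\item[(b)] by each interval $(\xi_i,\xi_i+r)$ if $\l_0\leqslant|\k|\leqslant2\l_0$.
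\end{itemize}
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lm2} after the scaling (\ref{scale}). In both cases the rescaled value of $|\k|$ exceeds a positive power of $\l_0$, so we only need to check (\ref{B}).

(a) Here $V$ is the sum of $s$, $U_l^0$, $T_t$ and the small mirrors, and $B$ is bounded uniformly in $\l_0$. The term $U_l^0$ satisfies the last two conditions in (\ref{B}) with $\d_0/2$ in place of $\d_0$. By (\ref{T}), the term $T_t$ satisfies them with $o(1)$ in place of $\d_0$. The small mirrors contribute at most $Cq^{-a-3}$ to $B$, and they contribute nothing for $y<\frac1{2q}$. In the last condition we have $y'\leqslant2y$, so they matter only for $y\geqslant\frac1{4q}$. For such $y$ we have $q^{-a-3}=o(y^a)$.

(b) Here $V$ is the sum of $s$, $U_l^0$, $T_t$ and the main mirror. On $(\xi_i,\xi_i+r)$ its Lipschitz constant is at most $Cq^{a+2}$. So the Lipschitz constant of $B$ is at most $Cr^{1/2}q^{a+2}=C/q$. Finally, $|B|\leqslant Cq^{a+3}\leqslant C\l_0^{\g/10}$, while $|\k|r^{5/2}\geqslant\l_0^{1/2}$.
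\end{proof}

Part (a) does not cover small $|\k|$, which corresponds to waves running almost parallel to a mirror. In the next subsection we choose $t$ so that no such waves have $\l$ near $\l_0$.

\subsection{Choice of the parameters}

Let $K:=\{\pm\l_0,\pm2\l_0\}$. For $\k\in K$ we consider the operator
\begin{equation*}
h_l^t(\k):=-\frac{d^2}{dx^2}-\k U_l^t\quad\text{in } L_2(\R),\qquad h_l^t(\k)\geqslant-\frac{\l_0}{10}.
\end{equation*}
By $h_{l,i}^t(\k)$ we denote the same operator on $(\xi_{i-1},\xi_{i+2})$ with the Dirichlet conditions. Its $n$th eigenvalue is at least $(\pi nq/3)^2-\l_0/10$. So only eigenvalues with $n\leqslant C\l_0^{1/2}/q$ can lie in $(-\infty,2\l_0]$. Let $\Sigma_l^t$ be the set of all eigenvalues not exceeding $2\l_0$ of the operators $h_{l,i}^t(\k)$, $\k\in K$, $i\in\Z$. By periodicity, $\Sigma_l^t$ has at most $C\l_0^{1/2}$ points.

\begin{lemma}\label{lm5}
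If $\k\in K$, $\mu\in\spec h_l^t(\k)$ and $\mu\leqslant\frac32\l_0$, then $\dist(\mu,\Sigma_l^t)\leqslant1$.
\end{lemma}

\begin{proof}
Let $g$ be a non-trivial quasi-periodic solution of $h_l^t(\k)g=\mu g$. Choose $i$ that maximizes the norm of $g$ in $L_2(\xi_i,\xi_{i+1})$. By Lemma~\ref{lm4}(b) with $s=\mu/\k$, we can cut $g$ off inside $(\xi_{i-1},\xi_{i-1}+r)$ and $(\xi_{i+1},\xi_{i+1}+r)$. We get an approximate eigenfunction of $h_{l,i}^t(\k)$ with relative error $O(\l_0^{-\infty})$.
\end{proof}

\begin{lemma}\label{lm6}
For large $\l_0$ there are sequences $t^1,t^2,t^3$ such that the sets $\Sigma_l:=\Sigma_l^{t^l}$ obey
\begin{equation}\label{gap}
\dist(\l_0,\Sigma_m+\Sigma_n)\geqslant G\quad\text{for } m\ne n.
\end{equation}
\end{lemma}

\begin{proof}
We take $t^1=0$ and choose $t^2$ and $t^3$ in turn. At each of the two steps, $\Sigma_l^t$ must avoid the $G$-neighbourhood $Z$ of the points $\l_0-\mu$, where $\mu$ runs over the sets already chosen. The measure of $Z$ is at most $CG\l_0^{1/2}$.

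Let $t_i$, $i\in\Z/q\Z$, be independent and uniformly distributed in $[0,1]$. Let $\mathcal{E}_i$ be the event that, for some $\k\in K$, the operator $h_{l,i}^t(\k)$ has an eigenvalue in $Z\cap(-\infty,2\l_0]$. This event depends only on $t_{i-1},\ldots,t_{i+2}$. Adding the same number $\theta$ to these four parameters shifts all eigenvalues by $-\k q^{\eta-1}\theta$. Integrating first along the direction $(1,1,1,1)$, we obtain
\begin{equation*}
\mathbb{P}(\mathcal{E}_i)\leqslant C\,\frac{\l_0^{1/2}}q\cdot\frac{G\l_0^{1/2}}{\l_0q^{\eta-1}}=Cq^{-\eta/2}.
\end{equation*}
We use the Lov\'asz local lemma \cite[Cor.~5.1.2]{AS}. It says that finitely many events can all be avoided with positive probability if each has probability at most $P$, each is independent of the family of all other events except at most $D$, and $eP(D+1)\leqslant1$. In our case $D=6$ and $P\to0$ as $\l_0\to\infty$.
\end{proof}

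From now on $U_l:=U_l^{t^l}$, $h_l:=h_l^{t^l}$ and $\e:=\e(U)$.

\subsection{Reduction to one cell}

Let $k$ be generic, and let $\l$ be an eigenvalue of $\Op_\e(k)$ with $|\l-\l_0|<1$. We take $\tau$, $s_l$ and $g_l$ from Lemma~\ref{lm1}. Then $|\k_l|\leqslant3\l_0$. We claim that
\begin{equation}\label{large}
|\k_l|\geqslant G/5,\qquad l=1,2,3.
\end{equation}
Suppose that this fails for some $l$, and let $m$, $n$ be the other two indices. Put $\k_m^0:=\l_0(\b_l-\b_m)\in K$. Since $\k_m=\k_l+\l(\b_l-\b_m)$, we have $|\k_m-\k_m^0|\leqslant G/5+2$. As $|U_m+s_m|\leqslant2$, equation (\ref{ode}) gives
\begin{equation*}
\dist\big(\k_m^0s_m,\spec h_m(\k_m^0)\big)\leqslant\tfrac25G+4.
\end{equation*}
The same holds for the index $n$. By (\ref{s}) we have $\k_m^0s_m+\k_n^0s_n=\l_0$. So there are points $\mu_m\in\spec h_m(\k_m^0)$ and $\mu_n\in\spec h_n(\k_n^0)$ with $|\mu_m+\mu_n-\l_0|\leqslant\frac45G+8$. Both are at least $-\l_0/10$, and hence both are at most $\frac32\l_0$. By Lemma~\ref{lm5},
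\begin{equation*}
\dist(\l_0,\Sigma_m+\Sigma_n)\leqslant\tfrac45G+10.
\end{equation*}
For large $\l_0$ this contradicts (\ref{gap}), and (\ref{large}) follows.

By (\ref{large}) and Lemma~\ref{lm4}(a), all three equations (\ref{ode}) are screened. Let $\tilde g_l$ be the periodic functions given by Lemma~\ref{lm3}. We put
\begin{equation*}
\tilde E_j:=c_j\p_j\big(\tilde g_1(x_1)\tilde g_2(x_2)\tilde g_3(x_3)\big).
\end{equation*}
We have $\frac12\leqslant|c_j|=\l/|\k_j|\leqslant\l$. Therefore $\|\tilde E\|\geqslant1$, and (\ref{res}) yields
\begin{equation*}
\|\curl\curl\tilde E-\l\e\tilde E\|=O(\l_0^{-\infty}).
\end{equation*}
The field $\tilde E$ is periodic, so
\begin{equation}\label{near}
\dist\big(\l,\spec\Op_\e(0)\big)=O(\l_0^{-\infty}).
\end{equation}
By (F1) this estimate holds for all $\l\in\spec\Op_\e\cap(\l_0-1,\l_0+1)$. By (F2) the operator $\Op_\e(0)$ has at most $C\l_0^{3/2}$ eigenvalues in $(0,\l_0+2]$. Hence the part of $\spec\Op_\e$ in $(\l_0-1,\l_0+1)$ has measure $O(\l_0^{-\infty})$ and does not fill this interval. Theorem~\ref{th1} is proved.

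\section{Isotropic media and scalar operators}

\subsection{Proof of Theorem \ref{th3}}

Let $\d'>0$ be small. By Theorem~\ref{th1}, mollification and (F3), there are a smooth periodic matrix $\e=\diag(\e_1,\e_2,\e_3)$ with $|\e_j-1|\leqslant\d'$ and a number $\l>0$ outside $\spec\Op_\e$. We approximate this medium by scalar ones in the sense of homogenization. Put
\begin{equation*}
\e_*:=1+2\d',\qquad b_j:=\big(1-\e_j^2/\e_*^2\big)^{1/2},\qquad a_{j,n}:=1+b_j(x)\cos2\pi nx_j,\qquad \e^{(n)}:=\e_*a_{1,n}a_{2,n}a_{3,n}.
\end{equation*}
The functions $\e^{(n)}$ are smooth and periodic, and $|\e^{(n)}-1|\leqslant C\sqrt{\d'}$. It remains to show that $\l\notin\spec\Op_{\e^{(n)}}$ for large $n$.

Otherwise, along a subsequence, there are normalized solutions of $\curl\curl E_n=\l\e^{(n)}E_n$ with convergent quasi-momenta. We may assume that $E_n\rightharpoonup E$ and $\e^{(n)}E_n\rightharpoonup D$ in $L_{2,loc}$. The fields $\curl E_n$ are divergence free and have bounded curl, so they are bounded in $H^1_{loc}$. Also $\|\curl E_n\|^2=\l(\e^{(n)}E_n,E_n)$ is bounded away from zero. Hence $\curl E\ne0$, the field $E$ is quasi-periodic, and $\curl\curl E=\l D$.

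We use the div-curl lemma \cite{Mu}. It says that if $v_n\rightharpoonup v$ and $w_n\rightharpoonup w$ in $L_{2,loc}$, and $\dv v_n$ and $\curl w_n$ are bounded in $L_{2,loc}$, then $v_n\cdot w_n\to v\cdot w$ as distributions. Let $e_j$ be the $j$th coordinate vector and $w_n:=e_j/a_{j,n}$. Then $\curl w_n$ and $\dv\e^{(n)}w_n$ are bounded, and
\begin{equation*}
w_n\rightharpoonup(1-b_j^2)^{-1/2}e_j=\frac{\e_*}{\e_j}e_j,\qquad \e^{(n)}w_n\rightharpoonup\e_*e_j.
\end{equation*}
We pass to the limit on both sides of the identity $(\e^{(n)}E_n)\cdot w_n=(\e^{(n)}w_n)\cdot E_n$ and get $D_j=\e_jE_j$. By (F1) this gives $\l\in\spec\Op_\e$, a contradiction.

\subsection{Proof of Theorem \ref{th4}}

We fix a small $r>0$ and let
\begin{equation*}
U(x):=\sum_{n\in\Z}\Phi_r(x-n),\qquad \varrho(x):=1+\sum_{l=1}^dU(x_l).
\end{equation*}
A number $\l>0$ lies in the spectrum of $-\varrho^{-1}\Delta$ if and only if zero lies in the spectrum of $-\Delta-\l\varrho$. Separating variables, we see that in this case there are $s_l$ with $s_1+\ldots+s_d=1$ such that each equation $-g''=\l(U+s_l)g$ has a non-trivial quasi-periodic solution. Since $s_l\geqslant-\max|U|$, we have $|s_l|\leqslant2$.

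For large $\l$ we apply Lemma~\ref{lm2} with a constant $B$. It shows that these equations are screened, with $\l_0=\l$. The product of the functions $\tilde g_l(x_l)$ from Lemma~\ref{lm3} is an approximate eigenfunction of $-\varrho^{-1}\Delta$ on the torus $\R^d/\Z^d$. So $\l$ lies within $O(\l^{-\infty})$ of an eigenvalue of this operator. There are $O(\l^{d/2})$ such eigenvalues below $2\l$. Hence the measure of the spectrum in $[n,n+1]$ is $O(n^{-\infty})$, and the total measure is finite.

Let $\varrho_*$ be the mean value of $\varrho$. The map $\psi\mapsto\det(I+D^2\psi)-1$ acts from periodic $C^{2,\a}$ functions of zero mean to periodic $C^\a$ functions of zero mean. Its derivative at zero is the isomorphism $\Delta$. By the inverse function theorem, for small $r$ there is a small $\psi$ such that the diffeomorphism $\Psi(x):=x+\nabla\psi(x)$ has Jacobian $\varrho/\varrho_*$. The map $u\mapsto\varrho_*^{1/2}u\circ\Psi^{-1}$ is unitary from $L_2(\R^d,\varrho\,dx)$ to $L_2(\R^d)$. It transforms $-\varrho^{-1}\Delta$ into $-\dv A\nabla$ with
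\begin{equation*}
A:=\big(\varrho^{-1}D\Psi\,D\Psi^{\mathrm{T}}\big)\circ\Psi^{-1}.
\end{equation*}
This matrix is periodic and tends to the unit matrix in $C^\a$ as $r\to0$. Theorem~\ref{th4} is proved.

\section{Sharpness of the exponent}

Here we prove Theorem~\ref{th2}. We may assume that $\frac12<\a<1$. The proof of the next lemma is a simple version of the dyadic argument of Christ and Kiselev \cite{CK}.

\begin{lemma}\label{lm7}
Let $V\in C^\a$ be real and $1$-periodic. Let $S$ be a compact interval such that $V+s>0$ for $s\in S$. Consider the set of $s\in S$ for which $-g''=\omega^2(V+s)g$ has no non-trivial quasi-periodic solution. Its measure tends to zero as $\omega\to+\infty$.
\end{lemma}

\begin{proof}
Let $\tilde V$ be the mollification of $V$ at the scale $1/\omega$, so that $|V-\tilde V|\leqslant C\omega^{-\a}$ and $|\tilde V'|\leqslant C\omega^{1-\a}$. For a real solution $g$ we put
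\begin{equation*}
p:=\omega(\tilde V+s)^{1/2},\quad w:=\omega^2(V-\tilde V),\quad \phi:=\int_0^x\Big(p+\frac w{2p}\Big)dx,\quad z:=\frac{g'+\iu pg}{p^{1/2}}\,e^{-\iu\phi}.
\end{equation*}
A computation similar to (\ref{z}) gives
\begin{equation}\label{z2}
z'=fe^{-2\iu\phi}\bar z,\qquad f:=-\frac{\iu w+p'}{2p},\qquad |\p_s^jf|\leqslant C_j\omega^{1-\a}.
\end{equation}
For $x>y$ the derivative in $s$ of $\phi(x)-\phi(y)$ is comparable to $\omega(x-y)$, and the higher derivatives are $O(\omega(x-y))$. All this remains true for $s$ in a slightly larger interval.

For an interval $I\subset[0,1]$ let $m_I:=\int_Ife^{-2\iu\phi}dx$. We insert a smooth cut-off function in $s$, expand the square and integrate twice by parts in $s$:
\begin{equation*}
\int_S|m_I|^2ds\leqslant C\omega^{2-2\a}\int_I\int_I\frac{dx\,dy}{(1+\omega|x-y|)^2}\leqslant C\omega^{-2\theta}|I|,\qquad \theta:=\a-\tfrac12.
\end{equation*}
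Choose $n$ with $\omega\leqslant2^n<2\omega$. Let $\Omega_j$ be the sum of $|m_I|^2$ over the dyadic intervals of length $2^{-j}$. By Chebyshev's inequality,
\begin{equation}\label{Om}
\Omega_0+\ldots+\Omega_n\leqslant\omega^{-\theta}
\end{equation}
outside a set of $s$ of measure $O(\omega^{-\theta}\log\omega)$.

Fix $s$ obeying (\ref{Om}). We write the real-linear propagator of (\ref{z2}) over $I$ as $M_Iz=z+m_I\bar z+R_Iz$. Let $\rho_j$ be the sum of $\|R_I\|$ over the dyadic intervals of length $2^{-j}$. By (\ref{z2}), $\rho_n\leqslant C\omega^{-2\theta}$. If $I'$ and $I''$ are the left and the right halves of $I$, then
\begin{equation*}
R_I=R_{I'}+R_{I''}+(M_{I''}-1)(M_{I'}-1).
\end{equation*}
Hence $\rho_{j-1}\leqslant\rho_j+\rho_j^2+\Omega_j$. For large $\omega$, downward induction gives
\begin{equation*}
\rho_j\leqslant C\omega^{-2\theta}+9n\omega^{-2\theta}+\omega^{-\theta}\leqslant3\omega^{-\theta}\quad\text{for all } j.
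\end{equation*}
So $M_{[0,1]}=1+O(\omega^{-\theta/2})$. Since $p$ is periodic, the monodromy matrix of the equation is conjugate to $e^{\iu\phi(1)}M_{[0,1]}$. Its trace equals $2\cos\phi(1)+O(\omega^{-\theta/2})$. As $\p_s\phi(1)$ is comparable to $\omega$, this trace lies in $[-2,2]$ for all $s$ outside a set of measure $o(1)$.
\end{proof}

We now take $\tau=\frac12$ and
\begin{equation*}
s_1=\frac{1-s}2,\qquad s_2=s,\qquad s_3=-\frac{1+s}2,\qquad s\in\Big[\frac13,\frac23\Big].
\end{equation*}
These numbers obey (\ref{s}). By (\ref{small}), $\k_l(U_l+s_l)>0$ for all $l$, and $|\k_l|\geqslant\l/2$. By Lemma~\ref{lm7}, for each large $\l$ there is $s$ for which all three equations (\ref{ode}) have non-trivial quasi-periodic solutions. These solutions are not constant. By (\ref{res}), the field $E_j=c_j\p_j(g_1g_2g_3)$ is then a non-trivial quasi-periodic solution of the Maxwell equations. So the spectrum contains all large $\l$. By (F2) only finitely many bands meet a bounded interval, and Theorem~\ref{th2} follows.

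\end{document}
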